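# Diffeomorphism classification and inertia groups of 2-connected 8-manifolds and 6-connected 16-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kramer and Stolz proved that a manifold like a projective plane, of dimension $2m=8$ or $16$, is unchanged by connected sum with the exotic sphere. The same question has since been decided for all $(m-1)$-connected $2m$-manifolds. We classify all closed $(m-2)$-connected $2m$-manifolds, $m=4,8$, up to diffeomorphism, with no restriction on torsion or characteristic classes, and we determine their inertia groups. In dimension 8, the exotic sphere is absorbed if and only if a sequence of Gauss sums vanishes.

## 1. Introduction

Throughout, $m\in\{4,8\}$. Manifolds are smooth, closed and oriented, and diffeomorphisms preserve orientation. We have $\Theta_{2m}\cong\mathbb Z/2$ [KM], and $\Sigma$ denotes the exotic $2m$-sphere. We say that $M$ *absorbs* $\Sigma$ if $M\#\Sigma\cong M$, that is, if the inertia group of $M$ is nonzero.

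Let $Y=BO\langle m\rangle$ be the $(m-1)$-connected cover of $BO$. The normal Gauss map $M\to BSO$ of an $(m-2)$-connected manifold lifts uniquely to $Y$. A generator $p$ of $H^m(Y)\cong\mathbb Z$ pulls back to a class $p_M$, which is $p_1/2$ for $m=4$ and $p_2/6$ for $m=8$.

### Previous results

Kramer and Stolz [KS, Theorem A] proved that a simply connected $2m$-manifold with homology $\mathbb Z^3$ absorbs $\Sigma$. The strongest generalization I know is that an $(m-1)$-connected $2m$-manifold absorbs $\Sigma$ if and only if $4\nmid p_M$. This is proved by Senger–Zhang [SZ] and Nagy [Na], and they credit unpublished work of Crowley–Nagy and Crowley–Olbermann. It completes Wall's classification [Wa] in these dimensions.

Less was known about $(m-2)$-connected manifolds. Ishimoto's classification results [Is] assume torsion-free homology and hold modulo connected sum with homotopy spheres. Fang and Pan [FP] classify stably parallelizable manifolds with $H_m(M;\mathbb Q)=0$ up to homeomorphism. Inertia groups were known for special examples, such as products of spheres [Sc].

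### The classification

Let $M$ be an $(m-2)$-connected $2m$-manifold. We use three invariants.

**The form.** Let $H=H_m(M)/\text{torsion}$, let $\lambda$ be the intersection form, and let $p:H\to\mathbb Z$ be evaluation of $p_M$. Write $p^2$ for the square of the vector dual to $p$. A unimodular symmetric form with a functional, $(H,\lambda,p)$, is *admissible* if $p(h)\equiv\lambda(h,h)\pmod 2$ for all $h$, and $p^2-\operatorname{sign}\lambda$ is divisible by $224$ (for $m=4$) or $65024$ (for $m=8$).

**The pointed group.** A *pointed group* $(A,e)$ is a finitely generated abelian group with a chosen element. Let $A_M=H_m(Y,M)$, and let $e$ be the image of the generator of $H_m(Y)$ dual to $p$. Thus there is an exact sequence
$$H_m(M)\xrightarrow{\,p\,}\mathbb Z\xrightarrow{\,e\,}A_M\to H_{m-1}(M)\to0 .$$

**The quadratic invariant.** Let $P(A)$ be the $\mathbb F_2$-vector space generated by symbols $\beta(a)$, $a\in A$, subject to the requirement that
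$$\langle a,a'\rangle:=\beta(a+a')-\beta(a)-\beta(a')$$
be bilinear. Define finite vector spaces
$$T(A,e)=\begin{cases}P(A)/\operatorname{span}\{\beta(e),\ \langle a,a+e\rangle : a\in A\}& m=4,\\ P(A)/\operatorname{span}\{\beta(e)\}& m=8.\end{cases}$$
In §5 we define an invariant $\tau(M)\in T(A_M,e)$.

**Theorem 1.** *These invariants give a bijection between diffeomorphism classes of $(m-2)$-connected $2m$-manifolds and pairs consisting of*

* *an isomorphism class of admissible forms $(H,\lambda,p)$, and*
* *an isomorphism class of triples $(A,e,\tau)$, where $\tau\in T(A,e)$ and the annihilator of $e$ is $p(H)\subset\mathbb Z$.*

*Connected sum with $\Sigma$ replaces $\tau$ by $\tau+\langle e,e\rangle$ and preserves the other invariants.*

### The inertia group

For $j\ge2$ let $S_j$ be the finite set of homomorphisms $s:A_M\to\mathbb Z/2^j$ with $s(e)=1$. These are the trivializations of $p_M$ mod $2^j$ (see §3). In §4 we fix a $\mathbb Z/2$-valued bordism invariant $\chi$ of manifolds with a trivialization of $p$ mod 4, such that $\chi(\Sigma)=1$. Put
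$$q(s)=\chi(M,\ s \bmod 4),\qquad Z_j(M)=\sum_{s\in S_j}(-1)^{q(s)} .$$
We will see that if $\tau(M)=\sum_i\beta(a_i)$, then $q(s)=\sum_i\binom{s(a_i)}2 \bmod 2$.

**Theorem 2.** *Let $M$ be an $(m-2)$-connected $2m$-manifold.*

1. *$M$ absorbs $\Sigma$ if and only if $\tau(M)$ and $\tau(M)+\langle e,e\rangle$ lie in the same orbit of $\operatorname{Aut}(A_M,e)$.*
2. *For $m=4$, $M$ absorbs $\Sigma$ if and only if $Z_j(M)=0$ for all $j\ge2$.*
3. *If $H_{m-1}(M)$ has no 2-torsion, $M$ absorbs $\Sigma$ if and only if $Z_2(M)=0$.*
4. *$M$ absorbs $\Sigma$ if $p_M\notin4H^m(M;\mathbb Z)$, or if $x\cup Sq^2x\ne0$ for some $x\in H^{m-1}(M;\mathbb Z)$.*

Theorem A of [KS] is the case $H_{m-1}(M)=0$, $H=\mathbb Z$. The theorem of [SZ, Na] is the case $H_{m-1}(M)=0$, and we use their work as an input. What is new is the case of arbitrary $H_{m-1}(M)$. For $m=8$ with 2-torsion in $H_7(M)$, our answer is the finite orbit criterion (1). We show in §7 that (2) fails in that case.

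## 2. Results used

Besides standard homotopy theory and surgery below the middle dimension [Kr], we use the following results. A *normal $(m-1)$-smoothing* is an $m$-connected lift $M\to B$ of the normal Gauss map to a fibration $B\to BSO$.

**(I)** [Wa] Every admissible form is the form of a closed $(m-1)$-connected $2m$-manifold.

**(II)** [Mi, Gi] $\Omega_{2m}(Y)\cong\mathbb Z^2$. In particular, this bordism group is detected by Pontryagin numbers.

**(III)** [SZ, Theorems 7.14, 7.15; see also Na, Theorem 1.7] For $k\ge0$, the sphere $\Sigma$ is nonzero in the bordism group of the homotopy fibre of $p:Y\to K(\mathbb Z/k,m)$ if and only if $4\mid k$.

**(IV)** [Na, Theorem 1.2] Let $B$ be simply connected with $H_m(B)$ free. Let $f_i:M_i\to B$, $i=0,1$, be bordant normal $(m-1)$-smoothings of $2m$-manifolds. Suppose that some isomorphism $H_m(M_0)\to H_m(M_1)$ preserves the intersection forms and commutes with the maps to $H_m(B)$. Then $M_0\cong M_1$.

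**(V)** (The Goodwillie tower of $\Sigma^\infty\Omega^\infty$; see [AK].) For a $(k-1)$-connected spectrum $X$, $k\geq 1$, there is a natural map $\Sigma^\infty\Omega^\infty X\to P_2X$ with $(3k-1)$-connected fibre. There is a natural fibre sequence $D_2X\to P_2X\to X$, where $D_2X=(X\wedge X)_{hC_2}$.

We also record some elementary algebra. In $P(A)$, bilinearity gives
$$\langle a,a\rangle=\beta(2a),\qquad \beta(na)=n\beta(a)+\tbinom n2\langle a,a\rangle\quad(n\in\mathbb Z).\tag{2.1}$$
The bracket is symmetric and depends only on classes mod $2A$. The map $a\mapsto\langle a,a\rangle$ is additive, and $\beta(a)$ depends only on $a$ mod $4A$.

**Lemma 2.1.** *For $c\in A$ and $j\ge1$, the following are equivalent: every homomorphism $A\to\mathbb Z/2^j$ is even on $c$; $2^{j-1}c\in2^jA$; $c$ is congruent mod $2A$ to an element killed by $2^{j-1}$.*

*Proof.* The ring $\mathbb Z/2^j$ is self-injective. So some homomorphism is odd on $c$ exactly when $c$ has order $2^j$ in $A/2^jA$. The last two conditions are equivalent because $2^{j-1}c=2^ja$ means $2^{j-1}(c-2a)=0$. ∎

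## 3. Normal types

For a pointed group $(A,e)$, let $B(A,e)$ be the homotopy fibre of
$$Y\xrightarrow{p}K(\mathbb Z,m)\xrightarrow{e}K(A,m).$$
With functorial Eilenberg–Mac Lane spaces, this is a functor from pointed groups to fibrations over $Y$, with fibre $K(A,m-1)$. Write $\Omega(A,e)$ for the bordism group of $2m$-manifolds with normal $B(A,e)$-structure.

Let $d\mathbb Z$ be the annihilator of $e$. The space $B=B(A,e)$ is $(m-2)$-connected, with $\pi_{m-1}B=A/\mathbb Ze$ and $\pi_mB=d\mathbb Z\subset\pi_mY$. Its higher homotopy groups are those of $Y$. The Serre spectral sequence gives $H_{m+1}(Y,B)=H_m(K(A,m-1))=0$. Hence
$$p:H_m(B)\to\mathbb Z\ \text{ is injective.}\tag{3.1}$$

Let $M$ be $(m-2)$-connected. The pair $(Y,M)$ is $(m-1)$-connected, so $H^m(Y,M;A)=\operatorname{Hom}(A_M,A)$. Since $H^{m-1}(Y;A)=0$, lifts of $M\to Y$ to $B(A,e)$ correspond bijectively to relative classes restricting to $p\cdot e$ on $Y$. These are the pointed homomorphisms $A_M\to A$. The homomorphism belonging to a lift is the induced map $H_m(Y,M)\to H_m(Y,B)=A$. In particular, $S_j\neq\emptyset$ if and only if $2^j$ divides $p_M$.

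If this homomorphism is an isomorphism, the lift is $m$-connected. This follows from the relative Hurewicz theorem and the homotopy sequence of $(Y,B,M)$, since $\pi_i(Y,B)=0$ for $i\neq m$. So the identity of $A_M$ gives a canonical normal $(m-1)$-smoothing, and a canonical class
$$[M]\in\Omega(A_M,e).$$
A homotopy sphere has pointed group $(\mathbb Z,1)$, so it has a unique $B(A,e)$-structure for each $(A,e)$.

**Lemma 3.1.** *Every torsion element of $\Omega(A,e)$ is represented by an $(m-2)$-connected manifold $N$ such that $H_m(N;\mathbb Q)=0$ and $H_{m-1}(N)\to H_{m-1}(B)$ is an isomorphism.*

*Proof.* By surgery below the middle dimension, represent the element by a normal $(m-1)$-smoothing $N'\to B$. The bordism invariants $\operatorname{sign}\lambda$ and $p^2$ vanish. A unimodular form of signature zero is split over $\mathbb Q$. By Witt's theorem, the isotropic vector dual to $p$ therefore lies in a Lagrangian direct summand $L\subset H$. Then $p|_L=0$.

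The Hurewicz map $\pi_mN'\to H_mN'$ is onto. By the Whitney trick, a basis of $L$ is represented by disjoint embedded $m$-spheres. Their normal bundles are stably trivial and have Euler number zero, so they are trivial. The fibre of $B\to BSO$ has $\pi_m=0$, so the $B$-structure extends over the trace of the surgeries on these spheres.

Let $N$ be the result. The spheres have dual homology classes, so their meridians are null-homologous in the complement. Thus $H_{m-1}$ and its map to $H_{m-1}(B)$ are unchanged. The Euler characteristic then gives $b_m(N)=b_m(N')-2\operatorname{rank}L=0$. ∎

For $(A,e)=(\mathbb Z,1)$, the manifold $N$ is a homotopy sphere. Together with (III), this gives
$$\operatorname{Tors}\Omega(\mathbb Z,1)=\{0,[\Sigma]\}\cong\mathbb Z/2.\tag{3.2}$$

## 4. The bordism groups

Let $Q(A)=\pi_{2m}\Sigma^\infty K(A,m-1)$ be the reduced framed bordism group of the fibre of $B(A,e)\to Y$. Inclusion of the fibre gives a natural map
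$$\psi:Q(A)\to\Omega(A,e).$$
Denote its kernel by $R(A,e)$. The use of $D_2$ in such calculations follows Stolz [St] and [SZ]. Framed bordism of $K(A,m-1)$, and quadratic refinements of $x\,Sq^2y$, also occur in [FP].

**Lemma 4.1.** *The image of $\psi$ is the kernel of $\Omega(A,e)\to\Omega_{2m}(Y)$. There is a map $\partial:H_{m+2}(Y)\otimes A\to Q(A)$, natural in $(A,e)$, such that*
$$R(A,e)=e_*R(\mathbb Z,1)+\operatorname{im}\partial .$$
*For $m=8$ we have $\partial=0$.*

*Proof.* The fibre of the map of Thom spectra $MB\to MY$ is the homotopy colimit of a parametrized spectrum $E$ over $Y$, with fibres equivalent to $\Sigma^\infty K(A,m-1)$. Let $F(A,e)$ be $\pi_{2m}$ of this homotopy colimit. There is a natural exact sequence
$$\Omega_{2m+1}(Y)\to F(A,e)\to\Omega(A,e)\to\Omega_{2m}(Y).\tag{4.1}$$

Consider the fibrewise Postnikov sequence $E_{\ge m}\to E\to E_{\le m-1}$. Since $Y$ is simply connected, the last term is constant with value $\Sigma^{m-1}HA$. By the Freudenthal theorem, the fibres of $E_{\ge m}$ are $(2m-3)$-connected. In the Atiyah–Hirzebruch spectral sequence for $E_{\ge m}$, all terms of positive base degree therefore have total degree at least $3m-2\ge2m+2$. So $\pi_{2m}$ of its homotopy colimit is $Q(A)$, by inclusion of the fibre. We obtain a natural exact sequence
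$$H_{m+2}(Y;A)\xrightarrow{\partial}Q(A)\to F(A,e)\to H_{m+1}(Y;A).\tag{4.2}$$
The composite $Q(A)\to F(A,e)\to\Omega(A,e)$ is $\psi$.

By Bott periodicity, a generator $S^m\to Y$ is 5-connected for $m=4$ and 11-connected for $m=8$. So $H_{m+1}(Y)=0$ in both cases, and $H_{m+2}(Y)=0$ for $m=8$. As $H_m(Y)$ is free, the last group in (4.2) vanishes and the first is $H_{m+2}(Y)\otimes A$. This proves the statements about the image and about $m=8$.

Clearly $e_*R(\mathbb Z,1)+\operatorname{im}\partial\subset R(A,e)$. Conversely, let $z\in R(A,e)$. Its image in $F(A,e)$ comes from some $w\in\Omega_{2m+1}(Y)$. Lift the image of $w$ in $F(\mathbb Z,1)$ to $z'\in Q(\mathbb Z)$. Then $z'\in R(\mathbb Z,1)$, and $z-e_*z'\in\operatorname{im}\partial$. ∎

**Lemma 4.2.** *There is a natural map $\iota:A\otimes A\otimes\mathbb Z/2\to Q(A)$ with the following properties.*

1. *$Q(A\oplus A')=Q(A)\oplus Q(A')\oplus(A\otimes A'\otimes\mathbb Z/2)$, and the last summand is included by $\iota$.*
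2. *For $A=\mathbb Z$, the cokernel of $\iota$ has order 2.*
3. *$Q(\mathbb Z)\to Q(\mathbb Z/k)$ is onto.*

*Proof.* Put $X=\Sigma^{m-1}HA$ and $X'=\Sigma^{m-1}HA'$. Since $3m-4\ge2m$, (V) gives $Q(A)\cong\pi_{2m}D_2X$ naturally.

The fibre of the product $H\mathbb Z\wedge H\mathbb Z\to H\mathbb Z$ is 1-connected, with $\pi_2=\mathbb Z/2$. Hence the fibre of $X\wedge X'\to X\wedge_{H\mathbb Z}X'$ is $(2m-1)$-connected, with $\pi_{2m}=A\otimes A'\otimes\mathbb Z/2$. The target has no homotopy in degrees $\ge2m$, so this group is also $\pi_{2m}(X\wedge X')$. Define $\iota$ by the map $X\wedge X\to D_2X$. Then (1) follows from
$$D_2(X\vee X')=D_2X\vee D_2X'\vee(X\wedge X').$$

Taking $X'=X$ and passing to homotopy orbits identifies the cokernel of $\iota$ with
$$U(A)=\pi_{2m}\big((X\wedge_{H\mathbb Z}X)_{hC_2}\big).$$
As $m-1$ is odd, $U(\mathbb Z)=H_2(C_2;\mathbb Z^{\rm sign})=\mathbb Z/2$. This is (2).

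For $A=\mathbb Z/k$ with $k>0$, model $X$ by the chain complex with generators $x,y$ of degrees $m-1,m$ and $dy=kx$. Consider $(X\otimes X)/\mathbb Z(x\otimes x)$. It consists of a free $\mathbb Z[C_2]$-module of rank one in degree $2m-1$, and the trivial module $\mathbb Z(y\otimes y)$ in degree $2m$. On coinvariants the differential is multiplication by $2k$. So its homotopy orbits have no homology in degree $2m$, and $U(\mathbb Z)\to U(\mathbb Z/k)$ is onto. The map on the sources of $\iota$ is also onto, which gives (3). ∎

In particular $Q(A)$ is finite. By Lemma 4.1 and (II),
$$\operatorname{im}\psi=\operatorname{Tors}\Omega(A,e)=\ker\big(\Omega(A,e)\to\Omega_{2m}(Y)\big).\tag{4.3}$$
By Lemma 4.2(3), (3.2) and (III),
$$\operatorname{Tors}\Omega(\mathbb Z/k,1)=\begin{cases}\{0,[\Sigma]\}\cong\mathbb Z/2&4\mid k,\\0&4\nmid k.\end{cases}\tag{4.4}$$
The torsion of a finitely generated abelian group is a direct summand. So we can fix, once and for all, a homomorphism
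$$\chi:\Omega(\mathbb Z/4,1)\to\mathbb Z/2\quad\text{with}\quad\chi[\Sigma]=1 .$$

For $z\in Q(A)$ represented by $N\to K(A,m-1)$, and $x,y\in\operatorname{Hom}(A,\mathbb Z/2)$, put $b_z(x,y)=\int_Nx\,Sq^2y$.

**Proposition 4.3.** *There is a natural isomorphism $P(A)\cong Q(A)$ under which $b_{\beta(a)}(x,y)=x(a)y(a)$. In $\Omega(\mathbb Z,1)$ we have $\psi\beta(1)=0$ and $\psi\langle1,1\rangle=[\Sigma]$.*

*Proof.* *Step 1: the group $Q(\mathbb Z)$.* Let $b:Q(\mathbb Z)\to\mathbb Z/2$ be $z\mapsto b_z(x,x)$, where $x$ is the nonzero class. We claim that $b$ is onto.

The sphere $S^{m+1}$ has one, but not two, linearly independent vector fields. Write $TS^{m+1}=\xi\oplus\mathbb R$. The sphere bundle $S(\xi)$ is stably parallelizable and has no section. Its $(m+1)$-cell is therefore attached to the fibre $S^{m-1}$ by $\eta$. So $x\,Sq^2x\ne0$ on $S(\xi)$, proving the claim.

The map $\psi:Q(\mathbb Z)\to\operatorname{Tors}\Omega(\mathbb Z,1)=\mathbb Z/2$ is also onto. Suppose that $\ker\psi=\ker b$. The map $H_{m+2}(Y)\to H_{m+2}(Y)\otimes\mathbb Z/2$ is onto, so by Lemma 4.1, $R(\mathbb Z/2,1)$ is the image of $R(\mathbb Z,1)$. The nonzero homomorphism $z\mapsto b_z(x,x)$ on $Q(\mathbb Z/2)$ would then descend to $\operatorname{Tors}\Omega(\mathbb Z/2,1)$. This contradicts (4.4).

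The two kernels are thus different, and $|Q(\mathbb Z)|\le4$ by Lemma 4.2. Hence $(\psi,b):Q(\mathbb Z)\to(\mathbb Z/2)^2$ is an isomorphism, and $\iota(1\otimes1)\neq0$. Let $\beta\in Q(\mathbb Z)$ be the element with $\psi(\beta)=0$ and $b(\beta)=1$.

*Step 2: a surjection $P(A)\to Q(A)$.* For $a:\mathbb Z\to A$ put $\beta(a)=a_*\beta$. Then $2\beta(a)=0$ and $b_{\beta(a)}(x,y)=x(a)y(a)$.

In $Q(\mathbb Z^2)$, the element $\beta(1,1)-\beta(1,0)-\beta(0,1)$ lies in the last summand of Lemma 4.2(1). It is nonzero, as one sees by evaluating $b$ on the two coordinate functions. By naturality,
$$\beta(a+a')-\beta(a)-\beta(a')=\iota(a\otimes a').$$
This is bilinear, so we get a natural map $P(A)\to Q(A)$. The element $\langle1,1\rangle=\beta(2)=\iota(1\otimes1)$ is nonzero and has $b=0$. Hence $\psi\langle1,1\rangle=[\Sigma]$, and the map is onto for $A=\mathbb Z$. By Lemma 4.2(1) and (3), it is onto for every $A$.

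*Step 3: injectivity.* Let $a_1,\dots,a_r$ lift a basis of $A/2A$. They generate $A/4A$. So $P(A)$ is spanned by the $\beta(a_i)$, the $\langle a_i,a_k\rangle$ with $i<k$, and the $\langle a_i,a_i\rangle$. The forms $b$ of the first two families are a basis of the symmetric bilinear forms on $\operatorname{Hom}(A,\mathbb Z/2)$. The third family has $b=0$.

An element of the kernel is therefore of the form $\langle a,a\rangle=\beta(2a)$. If $2a\in4A$, it is zero in $P(A)$. Otherwise Lemma 2.1 gives $\varphi:A\to\mathbb Z/4$ with $\varphi(a)=1$. Then $\psi\varphi_*\langle a,a\rangle=[\Sigma]\ne0$ in $\Omega(\mathbb Z/4,1)$, so the element is not in the kernel. ∎

**Proposition 4.4.** *The map $\psi$ induces a natural isomorphism $T(A,e)\cong\operatorname{Tors}\Omega(A,e)$, which takes $\langle e,e\rangle$ to $[\Sigma]$.*

*Proof.* By Proposition 4.3, $\psi\langle e,e\rangle=[\Sigma]$, and $e_*R(\mathbb Z,1)$ is spanned by $\beta(e)$. For $m=8$, Lemma 4.1 and (4.3) finish the proof.

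Let $m=4$, and first take $A_0=\mathbb Ze\oplus\mathbb Zu$. Then $B(A_0,e)=BO\langle8\rangle\times K(\mathbb Z,3)$. Since $BO\langle8\rangle$ is 7-connected,
$$\Omega(A_0,e)=\Omega(\mathbb Z,1)\oplus Q(\mathbb Zu).$$
Its torsion subgroup has as a basis the images of $\langle e,e\rangle$, $\beta(u)$ and $\langle u,u\rangle$. Write
$$\psi\langle u,e\rangle=\psi\big(c_1\langle e,e\rangle+c_2\beta(u)+c_3\langle u,u\rangle\big).$$
Apply the pointed map $A_0\to\mathbb Z$ with $u\mapsto k$. By (2.1), $k\equiv c_1+c_2\binom k2+c_3k \pmod 2$ for all $k$. So $c_1=c_2=0$ and $c_3=1$. Now $Q(A_0)$ has dimension 5 and its image has dimension 3. Hence $R(A_0,e)$ is spanned by the two independent elements $\beta(e)$ and $\langle u,u+e\rangle$.

For general $(A,e)$, consider the pointed maps $A_0\to A$, $u\mapsto a$. They show that $\langle a,a+e\rangle\in R(A,e)$ for all $a$. Also, the images of $H_6(Y)\otimes A_0$ under these maps generate $H_6(Y)\otimes A$. So $\operatorname{im}\partial$ lies in the span of $\beta(e)$ and the elements $\langle a,a+e\rangle$. Lemma 4.1 and (4.3) now give the result. ∎

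From now on we identify $T(A,e)$ with $\operatorname{Tors}\Omega(A,e)$.

## 5. Proof of Theorem 1

**Admissibility.** Every class in $H_m(M)$ is represented by an embedded sphere. For an $m$-plane bundle over $S^m$, the Euler number is congruent to $p$ mod 2. This gives the parity condition. The manifold $M$ is spin, and its rational Pontryagin classes of positive degree lie in degrees $m$ and $2m$. As in the $(m-1)$-connected case, the signature theorem gives
$$\hat A(M)=\frac{p^2-\operatorname{sign}\lambda}{224}\quad(m=4),\qquad \hat A(M)=\frac{p^2-\operatorname{sign}\lambda}{65024}\quad(m=8).$$
This is an integer, so the form is admissible.

**Definition of $\tau$.** Let $p(H)=d\mathbb Z$. By (I), choose an $(m-1)$-connected manifold $M_0$ with the same form as $M$. Its pointed group is $(\mathbb Z/d,1)$. If $4\mid d$, replace $M_0$ by $M_0\#\Sigma$ if necessary, so that $\chi$ vanishes on the image of $[M_0]$ in $\Omega(\mathbb Z/4,1)$.

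The form determines the Pontryagin numbers. By (II), (4.3) and (4.4), the class $[M_0]\in\Omega(\mathbb Z/d,1)$ therefore depends only on the form. Let $i:(\mathbb Z/d,1)\to(A_M,e)$ be the inclusion, and define
$$\tau(M)=[M]-i_*[M_0].$$
This class has vanishing Pontryagin numbers, so it lies in $T(A_M,e)$. It is natural under diffeomorphisms. The forms and pointed groups of $M$ and $M\#\Sigma$ are canonically identified, and Proposition 4.4 gives $\tau(M\#\Sigma)=\tau(M)+\langle e,e\rangle$.

**Injectivity.** Suppose that $M$ and $M'$ have isomorphic forms, and that an isomorphism $\gamma:(A_M,e)\to(A_{M'},e')$ takes $\tau(M)$ to $\tau(M')$. Then $\gamma_*[M]=[M']$. So $M$ and $M'$ have bordant normal $(m-1)$-smoothings in $B=B(A_{M'},e')$.

By (3.1), $H_m(B)$ is free, and the maps from $H_m(M)$ and $H_m(M')$ to it are given by $p$. By Poincaré duality,
$$\operatorname{Tors}H_m(M)\cong\operatorname{Tors}H_{m-1}(M)=\operatorname{Tors}(A_M/\mathbb Ze),$$
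and likewise for $M'$. So the isomorphism of forms lifts to an isomorphism $H_m(M)\to H_m(M')$ preserving $\lambda$ and $p$. By (IV), $M\cong M'$.

**Surjectivity.** Given $(H,\lambda,p)$ and $(A,e,\tau)$, choose $M_0$ as above and give it a $B(A,e)$-structure through $i$. Represent $\tau$ by a manifold $N$ as in Lemma 3.1, and put $M=M_0\#N$. Its form is $(H,\lambda,p)$.

The $B(A,e)$-structure of $M$ gives a pointed map $A_M\to A$. This is an isomorphism on the subgroups $\mathbb Z/d$ generated by the base points. It is also an isomorphism on the quotients, where it is $H_{m-1}(N)\to H_{m-1}(B)$. So it is an isomorphism, and it takes $\tau(M)$ to $[N]=\tau$. ∎

## 6. Proof of Theorem 2

Part (1) follows at once from Theorem 1. Each $Z_j$ is a diffeomorphism invariant, and $Z_j(M\#\Sigma)=-Z_j(M)$. This proves the "only if" statements of (2) and (3). (Such sums over tangential structures are, up to normalization, finite path integrals; compare [RS].) The converses require us to construct automorphisms.

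### Two lemmas

Write $A=A_M$ and $\tau=\tau(M)=\sum_i\beta(a_i)$. If $S_j\ne\emptyset$ then $4\mid d$, so $M_0$ contributes nothing to $q$. By (2.1),
$$q(s)=\sum_i\tbinom{s(a_i)}2 \bmod 2.$$

Let $G=A/\mathbb Ze=H_{m-1}(M)$. Let $x,y$ be homomorphisms from $G$ to $\mathbb Z$ or to groups $\mathbb Z/2^j$ with $j\geq 2$. Define
$$b(x,y)=\sum_ix(a_i)y(a_i)\in\mathbb Z/2,\qquad \kappa(x)=\sum_i\tbinom{x(a_i)}2\in\mathbb Z/2,$$
$$\delta x=\kappa(x)e+\sum_ix(a_i)a_i\in A/2A .$$
These depend only on the reductions of $x$ and $y$ mod 4. Modulo 2 we have
$$y(\delta x)=b(x,y),\qquad q(s+x)=q(s)+s(\delta x),\tag{6.1}$$
where in the second formula $s\in S_j$ and $x:G\to\mathbb Z/2^j$.

The classes $x,y$ are defined on $B(A,e)$ and vanish on $M_0$. So Proposition 4.3 shows that
$$b(x,y)=\int_Mx\,Sq^2y.\tag{6.2}$$

**Lemma 6.1.** *Let $\theta(a)=\sum_kx_k(a)u_k$, where the $x_k$ are homomorphisms as above and $u_k\in A$. If $x_k$ takes values in $\mathbb Z/2^j$, assume $2^ju_k=0$. Suppose that $b(x_k,x_l)=0$ for all $k,l$. Suppose also that $m=4$ or that every $u_k$ equals $e$. Then $1+\theta$ is a pointed endomorphism of $A$, and*
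$$(1+\theta)_*\tau=\tau+\sum_k\langle\delta x_k,u_k\rangle .$$

*Proof.* We have $\theta(e)=0$. By (2.1), the difference $\beta(a+\theta a)-\beta(a)$ equals
$$\sum_k\Big(x_k(a)\langle a,u_k\rangle+\tbinom{x_k(a)}2\langle u_k,u_k\rangle\Big)+\sum_kx_k(a)\beta(u_k)+\sum_{k<l}x_k(a)x_l(a)\langle u_k,u_l\rangle .$$
Sum this over $a=a_i$. The coefficients in the last two sums become $b(x_k,x_k)$ and $b(x_k,x_l)$, which vanish. In the first sum use $\langle u_k,u_k\rangle=\langle e,u_k\rangle$, which holds under either hypothesis. ∎

**Lemma 6.2.** *If $S_j\ne\emptyset$ and $Z_j(M)=0$, there are $x_j:G\to\mathbb Z/2^j$ and $c_j\in A$ with*
$$\delta x_j\equiv e+c_j \pmod{2A},\qquad 2^{j-1}c_j=0 .$$

*Proof.* The set $S_j$ is a torsor over $\operatorname{Hom}(G,\mathbb Z/2^j)$. By (6.1),
$$0=Z_j(M)^2=\sum_x\sum_{s\in S_j}(-1)^{s(\delta x)}.$$
The function $s\mapsto s(\delta x)$ is affine, so each inner sum is $0$ or $\pm|S_j|$. The term $x=0$ is positive, so some term is negative. Thus for some $x_j$ we have $s(\delta x_j)=1$ for all $s\in S_j$.

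Every $s\in S_j$ is then even on $\delta x_j-e$. The set $S_j$ generates $\operatorname{Hom}(A,\mathbb Z/2^j)$, so Lemma 2.1 provides $c_j$. ∎

### Proof of (4)

If $4\nmid p_M$, then $S_2=\emptyset$. Lemma 2.1 gives $2e\in4A$, so $\langle e,e\rangle=\beta(2e)=0$.

If $x:G\to\mathbb Z$ has $x\,Sq^2x\neq0$, then $\kappa(2x)=b(x,x)=1$ by (6.2). So $\delta(2x)=e$. By Lemma 6.1, the automorphism $a\mapsto a+2x(a)e$ takes $\tau$ to $\tau+\langle e,e\rangle$. In both cases (1) applies. ∎

### Proof of (3)

Suppose that $Z_2(M)=0$. By (4) we may assume $S_2\ne\emptyset$. Take $x_2,c_2$ from Lemma 6.2. Since $G$ has no 2-torsion, $x_2$ lifts to some $x:G\to\mathbb Z$, and $c_2=ke$ for some integer $k$. Applying an element of $S_2$ to $2c_2=0$ shows that $k$ is even.

So $\delta x=e$ and $b(x,x)=x(e)=0$. By Lemma 6.1, the automorphism $a\mapsto a+x(a)e$ takes $\tau$ to $\tau+\langle e,e\rangle$. ∎

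### Proof of (2)

Let $m=4$ and suppose that all $Z_j(M)$ vanish. Again we may assume $S_2\ne\emptyset$. Choose $x_j,c_j$ by Lemma 6.2 whenever $S_j\ne\emptyset$. We next choose an integer $J\ge2$ and an element $e'\equiv e\pmod{2A}$.

* If some $S_j$ is empty, let $J$ be the largest index with $S_J\neq\emptyset$. By Lemma 2.1, choose $e'$ with $2^Je'=0$.
* If no $S_j$ is empty, put $e'=e$, and choose $J$ so that $2^{J-2}$ kills the 2-primary torsion of $G$. Then $x_J$ mod 4 vanishes on the torsion of $G$. Replace $x_J$ by a homomorphism $G\to\mathbb Z$ with the same reduction mod 4. This does not change $\delta x_J$.

For $2\le j\le k\le J$, the value $x_k(c_j)$ is even, because $2^{j-1}c_j=0$. By (6.1), $x_k(c_j)\equiv b(x_j,x_k)\pmod 2$ for all $j,k$, and $b$ is symmetric. Hence
$$b(x_j,x_k)=0\quad\text{and}\quad x_k(c_j)\text{ is even,}\qquad\text{for all }2\le j,k\le J.\tag{6.3}$$

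Define
$$\theta(a)=x_J(a)\,e'+\sum_{j=2}^{J-1}\big(x_j(a)\,c_{j+1}+x_{j+1}(a)\,c_j\big).$$
The summands are modelled on Eichler transformations. Each term is well defined, by the bounds on the orders of $e'$ and the $c_j$.

We claim that $\theta$ is nilpotent. In the first case, let $C$ be the finite 2-group generated by $e',c_2,\dots,c_J$. Then $\theta(A)\subset C$. Each $x_k(e')$ is even, so (6.3) gives $\theta(C)\subset2C$.

In the second case, let $C$ be the finite 2-group generated by $c_2,\dots,c_J$. Then $\theta(A)\subset C+\mathbb Ze$ and $\theta(e)=0$. The integral homomorphism $x_J$ vanishes on $C$, so again $\theta(C)\subset2C$. This proves the claim.

Thus $1+\theta\in\operatorname{Aut}(A,e)$. By (6.3), Lemma 6.1 applies, and the resulting sum telescopes:
$$\begin{aligned}(1+\theta)_*\tau-\tau&=\langle e+c_J,e\rangle+\sum_{j=2}^{J-1}\big(\langle e+c_j,c_{j+1}\rangle+\langle e+c_{j+1},c_j\rangle\big)\\&=\langle e,e\rangle+\langle e,c_J\rangle+\sum_{j=2}^{J-1}\langle e,c_j+c_{j+1}\rangle\\&=\langle e,e\rangle+\langle e,c_2\rangle .\end{aligned}$$
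Finally, $\langle e,c_2\rangle=\langle c_2,c_2\rangle=\beta(2c_2)=0$. By (1), $M$ absorbs $\Sigma$. ∎

## 7. Consequences and sharpness

**Corollary 7.1.** *A 2-connected 8-manifold with $w_4\ne0$ is determined up to diffeomorphism by $(H,\lambda,p)$, together with $(A_M,e)$ and the form $\int_Mx\,Sq^2y$ on $\operatorname{Hom}(A_M,\mathbb Z/2)=H^3(M;\mathbb Z/2)$.*

*Proof.* Since $w_4=p_M \bmod 2$, no homomorphism $A_M\to\mathbb Z/2$ is nonzero on $e$. So $e\in2A_M$, and $T(A_M,e)=P(A_M)/\{\langle a,a\rangle\}$. By Step 3 of Proposition 4.3, $b$ identifies this quotient with the space of symmetric bilinear forms on $\operatorname{Hom}(A_M,\mathbb Z/2)$. Now apply (6.2) and Theorem 1. ∎

**Corollary 7.2.** *Up to diffeomorphism there are exactly four simply connected manifolds with the homology of $S^3\times S^5$, and exactly seven with the homology of $S^7\times S^9$. In each case exactly one has $Sq^2\neq0$. In particular, every manifold homotopy equivalent to $SU(3)$ is diffeomorphic to $SU(3)$.*

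*Proof.* Here $H=0$ and $A=\mathbb Ze\oplus\mathbb Za$. The automorphisms are $a\mapsto\pm a+ke$. For $m=8$, a basis of $T(A,e)$ is $\beta(a),\langle a,a\rangle,\langle a,e\rangle,\langle e,e\rangle$. For $m=4$, the middle two elements are identified. We have
$$\beta(a+ke)=\beta(a)+k\langle a,e\rangle+\tbinom k2\langle e,e\rangle,\qquad\beta(-a)=\beta(a)+\langle a,a\rangle .$$
So the elements involving $\beta(a)$ form one orbit. By (6.2), they are the elements with $Sq^2\ne0$.

On $c_0\langle e,e\rangle+c_1\langle a,e\rangle+c_2\langle a,a\rangle$, an automorphism acts by adding $k(c_1+c_2)$ to $c_0$. This gives six further orbits for $m=8$, and three for $m=4$. ∎

The following examples exist by Theorem 1, with $H=0$. Note that a term $\langle a,a'\rangle$ in $\tau$ contributes $s(a)s(a')$ to $q(s)$.

**No Gauss sum can be omitted from Theorem 2(2).** Fix $j\ge2$, and take
$$A=\mathbb Ze\oplus\mathbb Za\oplus(\mathbb Z/2^j)u\oplus(\mathbb Z/2^{j-1})v,\qquad\tau=\langle a,e+u\rangle+\langle e,v\rangle .$$
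Then $q(s)=s(a)(1+s(u))+s(v)$. For $k<j$, summing over $s(v)$ gives $Z_k=0$. For $k>j$, both $s(u)$ and $s(v)$ are even, and summing over $s(a)$ gives $Z_k=0$. For $k=j$, $s(v)$ is even and $s(u)$ is arbitrary, so $Z_j>0$.

**Theorem 2(2) fails for $m=8$.** Take
$$A=\mathbb Ze\oplus\mathbb Za\oplus(\mathbb Z/2)u,\qquad \tau=\langle a,a+u\rangle .$$
Then $q(s)=s(a)$, so all $Z_j$ vanish. Every automorphism fixes $u$ and sends $a$ to $\pm a+ke+\varepsilon u$. Since $\langle u,u\rangle=0$, it changes $\tau$ by $k(\langle e,u\rangle+\langle e,e\rangle)$. For $m=8$, both $\langle e,u\rangle$ and $\langle e,e\rangle$ are nonzero in $T(A,e)$: the first is detected by the form $b_z$ of §4, and the second by $q$. So the change is never $\langle e,e\rangle$, and this manifold does not absorb $\Sigma$.
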